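\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Irreducible factors of Gleason polynomials]{On the number of irreducible factors of a Gleason polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
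The Gleason polynomial of period $n$, whose roots are the parameters $c$ for which $0$ has exact period $n$ under $x^2+c$, has degree about $2^{n-1}$ and is conjectured to be irreducible over $\Q$. We prove that for every $n\geq 2$ it has at most $n^C$ irreducible factors, each of degree at least $2^n/n^C$, where $C$ is an absolute constant. So the degree of every center of a hyperbolic component of the Mandelbrot set equals its conjectured value up to a power of the logarithm. We also prove that the Misiurewicz polynomial of tail size $2$ and period $n$ has at most two irreducible factors for all large $n$.
\end{abstract}

\subjclass[2020]{Primary 11R09, 37P15}
\keywords{Gleason polynomial, Misiurewicz point, post-critically finite, Carlitz module}

\maketitle

\section{Introduction}

Let $f_c(x)=x^2+c$, and write $a_i=a_i(c)=f_c^i(0)$ for the orbit of its critical point. The polynomial $f_c$ is \textit{post-critically finite} if this orbit is finite. It then has an \textit{exact type} $(m,n)$, determined by the conditions that $a_0,\dots,a_{m+n-1}$ are distinct and $a_{m+n}=a_m$. The parameters of exact type $(m,n)$ are the roots of a monic polynomial $G_2(m,n)\in\Z[c]$ (see \cite{HT}), which is called a \textit{Gleason polynomial} if $m=0$ and a \textit{Misiurewicz polynomial} if $m\geq 2$. The roots of
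$$G_2(0,n)=\prod_{k\mid n}a_k(c)^{\mu(n/k)}$$
are the centers of the hyperbolic components of period $n$ of the Mandelbrot set $\cM$. Put $D_n=\sum_{k\mid n}\mu(n/k)2^k$, so that $2^{n-1}\leq D_n\leq 2^n$. For $n\geq2$, the degrees of $G_2(0,n)$ and $G_2(2,n)$ are $D_n/2$ and $D_n$.

The basic arithmetic question about these parameters is whether any two of the same type are Galois conjugate \cite{Milnor}, that is, whether $G_2(m,n)$ is irreducible over $\Q$. For $m\geq2$, Goksel \cite{G1} proved this for $n\leq 2$, and Buff, Epstein and Koch \cite{BEK} for $n=3$. Goksel \cite{G2} then showed that $G_2(m,n)$ has no more irreducible factors over $\Q$ than $G_2(0,n)$ has over $\F_2$. These arguments are local at the prime $2$. The irreducible factors of $G_2(0,n)$ over $\F_2$ have degree $n$ or $n/2$ (see \cite{BFKP}), so for large $n$ they leave room for about $2^{n-1}/n$ factors over $\Q$. Global methods have been used to determine the post-critically finite parameters in totally real fields \cite{NP} and in CM fields \cite{Sano}.

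Our results replace the exponential bound on the number of factors by a polynomial one.

\begin{corollary}\label{cor:factors}
There is an absolute constant $C$ such that, for every $n\geq 2$, the Gleason polynomial $G_2(0,n)$ has at most $n^C$ irreducible factors over $\Q$.
\end{corollary}

The roots of $a_k(c)$ are simple, so there are more than $D/2$ centers of degree at most $D$ over $\Q$. This count turns out to be almost exact.

\begin{corollary}\label{cor:count}
For $D\geq 2$, the number of $c\in\bar\Q$ such that $0$ is periodic under $f_c$ and $[\Q(c):\Q]\leq D$ is $O(D(\log D)^C)$.
\end{corollary}

For the Misiurewicz polynomials with the shortest possible tail we come within one factor of irreducibility.

\begin{corollary}\label{cor:two}
For all sufficiently large $n$, the polynomial $G_2(2,n)$ has at most two irreducible factors over $\Q$.
\end{corollary}

The first two corollaries follow from our main theorem, and the third from the theorem after it.

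\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, if $f_c$ has exact type $(0,n)$ with $n\geq 2$, then
$$[\Q(c):\Q]\geq \frac{2^n}{n^C}.$$
\end{theorem}

\begin{theorem}\label{thm:mis}
There is an absolute constant $C'$ such that, if $f_c$ has exact type $(2,n)$ with $n\geq 2$, then
$$[\Q(c):\Q]\geq\Bigl(\frac12-\frac{C'\log n}{n}\Bigr)\deg G_2(2,n).$$
\end{theorem}

We make two remarks, the first about the proof. Let $\beta$ be a fixed point of $f_c$. In the coordinates $\lambda=2\beta$ and $u=x-\beta$, the family becomes $u\mapsto u^2+\lambda u$. The points of the critical cycles of the $N$ conjugates of $c$ form a Galois-stable subset $\Sigma$ of the $(\lambda,u)$-plane, and they collide modulo $2$ in groups of $n$, because the dynamics reduces to Frobenius there. Hence a determinant which interpolates jets on $\Sigma$ is divisible by a large power of $2$. After normalization its logarithm is at least $n\log 2$, while an archimedean estimate makes it smaller unless $N$ is close to $2^n$. To see that the determinant can be chosen nonzero, we must show that no curve of small degree contains too much of $\Sigma$. Here we use reduction modulo $2$ a second time: over $\F_2[\lambda]$, the map $u^2+\lambda u$ is the Carlitz module, and in the Appendix we lift a height bound of Denis \cite{Denis} from there to characteristic $0$.

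Interpolation determinants are due to Laurent \cite{Laurent}. Extracting divisibility from congruences between points goes back to Dobrowolski \cite{Dob}, and is the basis of Heath-Brown's determinant method \cite{HB}. Lemma \ref{lem:equi} is an instance of the energy method of Favre and Rivera-Letelier \cite{FRL}.

The second remark is that we do not prove irreducibility. For Gleason polynomials, the $2$-adic gain and the archimedean loss have the same leading term once $N$ is within a power of $n$ of $2^n$, and our argument stops there. We have not tried to make $C$ small.

\section{Proofs of Main Results}

Fix $n\geq2$ and $m\in\{0,2\}$. Let $Z\subset\C$ be the set of conjugates of a parameter of exact type $(m,n)$, and let $N=|Z|\leq 2^n$. We write $\E$ for the average over $c\in Z$, and put $A=1$ if $m=0$ and $A=2$ if $m=2$. In both cases the cycle in the critical orbit is $\{a_2,\dots,a_{n+1}\}$. Implied constants are absolute unless they carry a subscript.

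The elements of $Z$ are algebraic integers in $\cM\setminus\{-2\}$. Recall that $|c|<2$ on $\cM\setminus\{-2\}$, and that for $c\in\cM$ a point $x$ with bounded orbit satisfies
$$|x|\leq R_c:=\tfrac12\bigl(1+\sqrt{1+4|c|}\bigr)\leq 2.$$

Put $g(u)=u^2+\lambda u$ and $u_s=g^s(u)\in\Z[\lambda,u]$. If $c=\beta-\beta^2$ and $\lambda=2\beta$, then $f_c(u+\beta)=g(u)+\beta$. Define
$$\Sigma=\{(2\beta,\ a_j(c)-\beta)\ :\ c\in Z,\ \beta-\beta^2=c,\ 2\leq j\leq n+1\}.$$
This is a Galois-stable set of $P=2nN$ points with algebraic integer coordinates. The polynomial $y=u_n-u_0$ vanishes on $\Sigma$.

Let $T\geq 1$. The \textit{$T$-jet} of $\varphi(\lambda,u)$ at $p=(2\beta,v)\in\Sigma$ is the vector of coefficients of $X^aY^b$, for $a+b<T$, in $\varphi(2\beta+2X,v+Y)$. Set
$$\tau=\frac{T(T+1)}2,\qquad \kappa=\sum_{a+b<T}a=\frac{T^3-T}{6}.$$
For $\varphi_1,\dots,\varphi_{\tau P}\in\Z[\lambda,u]$, let $\Delta$ be the determinant whose $i$th column lists the $T$-jets of $\varphi_i$ at all points of $\Sigma$. The Galois group permutes the rows, so $\Delta^2\in\Z$. We will always let $T\to\infty$ with $Z$ fixed.

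\begin{lemma}\label{lem:2adic}
If $\Delta\neq0$, then $\log|\Delta|\geq (nA\kappa-\tau)P\log 2$.
\end{lemma}

\begin{proof}
Embed the coordinates of $\Sigma$ in the ring of integers $O$ of a finite extension of $\Q_2$, and divide $\Sigma$ into classes according to reduction modulo the maximal ideal.

The reductions of the elements of $Z$ form a set $\bar Z$ which is stable under squaring, and $|\bar Z|\leq N/A$. Indeed, if $m=2$ then $(a_n)^2=(2)$ in $\Q(c)$ by (\cite{G1}, Theorem 1.3), so all ramification indices above $2$ are even. At a point of $\Sigma$ we have $\lambda\equiv0$ and $u=g^j(-\beta)\equiv\beta^{2^j}$, so $u^2+u\equiv c^{2^j}$ lies in $\bar Z$. Hence there are at most $2N/A$ classes.

Consider a class of $q$ points, and let $\mathfrak m\subset O[\lambda,u]$ be the maximal ideal of their common reduction. Since
\begin{equation}\label{eq:etale}
\frac{\partial y}{\partial u}=\prod_{s<n}(2u_s+\lambda)-1\equiv-1\pmod{\mathfrak m},
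\end{equation}
the completion at $\mathfrak m$ is $O[[\lambda,y]]$. Taking jets at the $q$ points extends continuously to this completion. So the vector in $O^{q\tau}$ attached to any $\varphi_i$ is an $O$-linear combination of the vectors attached to the monomials $\lambda^ay^b$. The vector attached to $\lambda^ay^b$ is divisible by $2^a$.

Suppose that $q\tau$ of these monomials give independent vectors, and that $n_b$ of them have $y$-exponent $b$. As $y$ vanishes at the $q$ points, we have
$$\sum_{j\geq b}n_j\leq q\sum_{b\leq j<T}(T-j),$$
with equality for $b=0$. Summing the complementary inequalities gives $\sum n_j(T-j)\geq q\sum (T-j)^2$. By Cauchy--Schwarz, $\sum n_j^2\geq q^2\sum(T-j)^2\geq 2q^2\kappa$. Therefore the $\lambda$-exponents of our monomials add up to at least
$$\sum_j \frac{n_j(n_j-1)}2\geq q^2\kappa-q\tau.$$
So every maximal minor of the rows belonging to this class has $2$-adic valuation at least $q^2\kappa-q\tau$. Summing over the classes, we have $\sum q=P$ and $\sum q^2\geq P^2/(2N/A)=nAP$. The lemma follows by Laplace expansion.
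\end{proof}

We now turn to upper bounds. For $p=(2\beta,v)\in\Sigma$, let $x_s=u_s(p)+\beta$, so that $x_0,x_1,\dots$ runs through the cycle of $f_c$. Let $\xi_s=u_s-u_s(p)$, viewed as a polynomial in $X$ and $Y$. Then $\xi_0=Y$ and
\begin{equation}\label{eq:xi}
\xi_{s+1}=2x_s\xi_s+\xi_s^2+2X\xi_s+2u_s(p)X,\qquad |u_s(p)|\leq4.
\end{equation}

\begin{definition}
A \textit{$t$-box} at $p$ consists of numbers $\rho,r_0,\dots,r_t\in(0,1]$ and $w_0,\dots,w_{t-1}>0$ such that, for all $s<t$,
$$2|x_s|r_s+r_s^2+10\rho\leq w_sr_s\qquad\text{and}\qquad r_{s+1}\leq w_sr_s.$$
Its \textit{cost} is $W_p=\log\bigl(w_0\cdots w_{t-1}/(\rho r_t)\bigr)$. We let $\|\varphi\|_p$ be the infimum of the sum of the absolute values of the coefficients, over all expressions of $\varphi$ as a polynomial in $X/\rho,\xi_0/r_0,\dots,\xi_t/r_t$.
\end{definition}

Note that $\|\cdot\|_p$ is submultiplicative, that $\|\lambda\|_p\leq 6$, and that $\|u_s\|_p\leq5$ for $s\leq t$.

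\begin{lemma}\label{lem:local}
Given a $t$-box at $p$, the determinant of the $T$-jets at $p$ of any polynomials $\varphi_1,\dots,\varphi_\tau$ has absolute value at most $e^{\kappa W_p}\prod_i\|\varphi_i\|_p$.
\end{lemma}

\begin{proof}
Let $B_s$ be the largest absolute value of this determinant when the $\varphi_i$ are monomials in $X/\rho,\xi_0/r_0,\dots,\xi_s/r_s$. Then $B_0=(\rho r_0)^{-\kappa}$. By multilinearity, it suffices to show that $B_{s+1}\leq B_s(w_sr_s/r_{s+1})^\kappa$.

If $\tau$ monomials have independent jets, then at most $\binom{T-b+1}2$ of them are divisible by $\xi_{s+1}^b$ for $1\leq b\leq T$, because $\xi_{s+1}$ vanishes at $p$. So the exponents of $\xi_{s+1}$ add up to at most $\kappa$. Thus replacing $\xi_{s+1}/r_{s+1}$ by $\xi_{s+1}/(w_sr_s)$ divides the determinant by at most $(w_sr_s/r_{s+1})^\kappa$. By \eqref{eq:xi}, $\xi_{s+1}/(w_sr_s)$ is a polynomial in $X/\rho$ and $\xi_s/r_s$ whose coefficients have absolute values adding up to at most $1$. So the new determinant is at most $B_s$ in absolute value.
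\end{proof}

To find boxes of small cost, we need the initial part of the critical orbit to be well separated for most $c\in Z$. Let $\cG_c(x)=\lim 2^{-l}\log^+|f_c^l(x)|$ and $\cG(c)=\cG_c(c)$. We use two standard facts (see \cite{CG}, Chapter VIII). First, $\cG_c(x)$ is H\"older continuous on $|c|,|x|\leq5$, with some exponent $\gamma\in(0,1]$. Second, $\cG(c)=\int\log|c-x|\,d\mu_\cM(x)$ for a probability measure $\mu_\cM$ on $\cM$. Put
$$\varepsilon=\tfrac12 n^{-3/\gamma}.$$

\begin{lemma}\label{lem:equi}
If $0\leq i<j$ and $2^j\leq N/n^8$, then
$$0\leq \E\log|a_j-a_i|\leq\E\log\max(|a_j-a_i|,2\varepsilon)=O(n^{-3}).$$
\end{lemma}

\begin{proof}
The polynomial $q=a_j-a_i\in\Z[c]$ is monic of degree $d=2^{j-1}$. It does not vanish on $Z$, since $j<n$. Taking norms gives the first inequality.

Let $\nu$ be the pullback under $q$ of the uniform probability measure on the circle of radius $2\varepsilon$ about $0$. It has mass $d$ and logarithmic potential $U=\log\max(|q|,2\varepsilon)$. Since $|f_c(x)|\geq3|x|$ whenever $|x|\geq\max(4,|c|)$, we have $|c|,|a_i|,|a_j|\leq5$ on the support of $\nu$. On that support,
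$$\tfrac12 d\,\cG(c)\leq\cG_c(a_j)-\cG_c(a_i)=O(n^{-3}).$$
Let $\sigma$ be the average of the uniform probability measures on the circles of radius $r=(2N)^{-1/\gamma}$ about the points of $Z$. On its support, $\cG=O(1/N)$.

The form $\langle\alpha,\alpha'\rangle=-\iint\log|x-x'|\,d\alpha\,d\alpha'$ is positive semidefinite on compactly supported signed measures of mass zero and finite energy. Take $\alpha=\sigma-\mu_\cM$ and $\alpha'=\nu-d\cdot\mu_\cM$. The discriminant of $Z$ is a nonzero integer, so subharmonicity gives $\langle\sigma,\sigma\rangle\leq N^{-1}\log(1/r)$. Hence
\begin{align*}
\langle\alpha,\alpha\rangle&=\langle\sigma,\sigma\rangle+2\textstyle\int\cG\,d\sigma=O(n/N),\\
\langle\alpha',\alpha'\rangle&=-d\log(2\varepsilon)+2d\textstyle\int\cG\,d\nu=O(dn),\\
\langle\alpha,\alpha'\rangle&=-\textstyle\int U\,d\sigma+d\int\cG\,d\sigma+\int\cG\,d\nu=-\int U\,d\sigma+O(n^{-3}).
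\end{align*}
By Cauchy--Schwarz, $\int U\,d\sigma=O(n^{-3})$. Finally, $\E\, U\leq\int U\,d\sigma$ because $U$ is subharmonic.
\end{proof}

\begin{lemma}\label{lem:box}
There is an absolute constant $\eta\in(0,1)$ with the following property. For $1\leq t\leq n$, there are $t$-boxes at the points of $\Sigma$, with $\rho\leq1/(15n^4)$, such that
$$\frac1P\sum_{p\in\Sigma}W_p\leq\bigl(t+(1-\eta)(n-\log_2N)\bigr)\log2+O(\log n).$$
\end{lemma}

\begin{proof}
We have $\prod_{c\in Z}|c+2|\geq1$ and $|c+2|\leq4$. So at least half of $Z$ lies in the compact set $\{c\in\cM:|c+2|\geq1/4\}$, on which $R_c<2$. This gives an absolute $\eta\in(0,1)$ with
\begin{equation}\label{eq:eta}
\E\log R_c\leq(1-\eta)\log2.
\end{equation}

Let $k=\max(2,\lfloor\log_2(N/n^8)\rfloor)$. Call $c\in Z$ \textit{bad} if $k>2$ and $|a_j-a_i|<\varepsilon$ for some $0\leq i<j\leq k$, and \textit{good} otherwise. By Lemma \ref{lem:equi}, each pair $(i,j)$ accounts for a proportion $O(n^{-3})$ of $Z$. So the proportion of bad parameters is $O(1/n)$. For $2\leq j\leq n+1$, put
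$$w(c,j)=\begin{cases}(2+2/n)|a_j|&\text{if $c$ is good and $j<k$,}\\ (2+2/n)R_c&\text{otherwise.}\end{cases}$$
In both cases, $w(c,j)\geq2|a_j|+2\varepsilon/n$.

Suppose that $c$ is good and $2\leq i<j\leq k$. The critical values $a_1,\dots,a_{j-i}$ of $f_c^{j-i}$ lie outside the open disc of radius $\varepsilon$ about $a_j$. So the inverse branch taking $a_j$ to $a_i$ is defined on this disc, and it is bounded by $3$ there. Cauchy's estimate gives $\prod_{i\leq s<j}|2a_s|\geq\varepsilon/3$.

Given $p\in\Sigma$, put $w_s=w(c,j)$ when $x_s=a_j$. Among at most $n$ consecutive $w_s$, those of the first kind form at most two runs, and the others exceed $1$. So any such product is at least $\varepsilon^2/9$. Define
$$r_0=\varepsilon/n,\qquad r_{s+1}=\min(r_0,w_sr_s),\qquad\rho=r_0^2\varepsilon^2/90.$$
Then $r_0\varepsilon^2/9\leq r_s\leq r_0$ for $s\leq t$, and so $r_s^2+10\rho\leq(2\varepsilon/n)r_s$. We obtain a $t$-box with $\rho\leq 1/(15n^4)$ and $\log(1/(\rho r_t))=O(\log n)$.

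For every $c\in Z$,
$$\sum_{j=2}^{n+1}\log w(c,j)\leq n\log2+1+\sum_{2\leq j<k}\log\max(|a_j|,2\varepsilon)+(n+2-k)\log R_c,$$
with an extra term $n\log(1/\varepsilon)$ on the right if $c$ is bad. By Lemma \ref{lem:equi} and \eqref{eq:eta}, the average of the left side over $Z$ is at most
$$\bigl(n+(1-\eta)(n-\log_2N)\bigr)\log2+O(\log n).$$
The average of $\log(w_0\cdots w_{t-1})$ over $\Sigma$ is $t/n$ times that average, and the lemma follows.
\end{proof}

Use these boxes, and put $\|\varphi\|=\max_p\|\varphi\|_p$. The Laplace expansion of $\Delta$ along the points of $\Sigma$ has at most $P^{\tau P}$ terms, and $\tau/\kappa\to0$. Thus, if for every large $T$ we have chosen the $\varphi_i$ with $\Delta\neq0$, then Lemmas \ref{lem:2adic}, \ref{lem:local} and \ref{lem:box} give
\begin{equation}\label{eq:master}
nA\leq t+(1-\eta)(n-\log_2N)+O(\log n)+\limsup_{T\to\infty}\frac1{\kappa P}\sum_{i}\log_2\|\varphi_i\|.
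\end{equation}

It remains to make $\Delta\neq0$ with $t$ close to $\log_2N$. For this we first describe the dynamics of $g$ at $\lambda=\infty$.

Let $K$ be $\Q$ or $\F_2$, and extend the degree function from $K((1/\lambda))$ to an algebraic closure. Put $\deg^+=\max(0,\deg)$. On the disc $\mathbb D=\{\deg v\leq1\}$, the map $g$ has two inverse branches
$$g_0(v)=\frac v\lambda-\frac{v^2}{\lambda^3}+\frac{2v^3}{\lambda^5}-\cdots,\qquad g_1(v)=-\lambda-g_0(v).$$
They have integer coefficients and disjoint images in $\mathbb D$, and each lowers the degree of a difference by $1$. So $g^{-l}(\mathbb D)$ is a union of $2^l$ disjoint \textit{discs of level $l$}, and two points of such a disc differ by an element of degree at most $1-l$.

For $\omega\in\{0,1\}^{\mathbb N}$, let $z_\omega=\lim g_{\omega_1}\circ\dots\circ g_{\omega_l}(0)$. For $K=\Q$ this lies in $\Z((1/\lambda))$, and its reduction $\bar z_\omega$ modulo $2$ is the corresponding point for $K=\F_2$. In both cases,
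\begin{equation}\label{eq:dist}
\deg(z_\omega-z_{\omega'})=1-l,
\end{equation}
where $l$ is the length of the longest common prefix of $\omega$ and $\omega'$.

Put $\Gamma(v)=\int\deg(v-z_\omega)\,d\omega$, where $d\omega$ is the uniform Bernoulli measure. By \eqref{eq:dist}, $\Gamma(z_\omega)=0$. Comparing $v$ with a nearest $z_\omega$ gives $0\leq\Gamma\leq1$ on $\mathbb D$, while $\Gamma=\deg$ outside $\mathbb D$. The identity $g(v)-z_\omega=(v-z_{0\omega})(v-z_{1\omega})$ gives $\Gamma\circ g=2\Gamma$. Hence $\Gamma=\lim2^{-l}\deg^+g^l$ is the local canonical height.

\begin{definition}
Let $F\in K[\lambda][u]$ be nonzero, with leading coefficient $F_0\in K[\lambda]$ and roots $\alpha_1,\dots,\alpha_\delta$. Its \textit{measure} is
$$M(F)=\int\deg F(z_\omega)\,d\omega=\deg F_0+\sum_i\Gamma(\alpha_i)\geq0.$$
\end{definition}

If $F$ is irreducible in $K[\lambda,u]$ and $\delta\geq1$, then $M(F)/\delta$ is the canonical height of its roots for $g$ over $K(\lambda)$. The following lemma is proved in the Appendix.

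\begin{lemma}\label{lem:height}
There is an absolute constant $c_1>0$ with the following property. If $F\in\Q[\lambda,u]$ has degree $\delta\geq1$ in $u$ and $M(F)<c_1(\log2\delta)^{-3}$, then all roots of $F$ are preperiodic for $g$.
\end{lemma}

We also need the theorem of Bousch \cite{Bousch} that the dynatomic polynomial $\Phi_n(c,x)=\prod_{k\mid n}(f_c^k(x)-x)^{\mu(n/k)}$, which is monic of degree $D_n$ in $x$, is irreducible over $\C(c)$.

\begin{lemma}\label{lem:jets}
There is an absolute constant $C_0$ with the following property. If $C_0n^4P\leq2^t\leq2^n$, then for all large $T$ there are monomials $\varphi_1,\dots,\varphi_{\tau P}$ of degree at most $2T$ in $\lambda,u_0,\dots,u_t$ with $\Delta\neq0$.
\end{lemma}

\begin{proof}
The functions $\lambda,u_0,\dots,u_t$ embed the plane as a closed subvariety of $\mathbb A^{t+2}_\Q$. Let $S$ be its projective closure and $H$ the hyperplane class. Let $E$ be the exceptional divisor of the blow-up of $S$ at $\Sigma$.

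It is enough to show that $H-E$ is nef. Indeed, $kH-E$ is ample for large $k$, so $2H-E$ is then ample. By Serre vanishing, $H^1(S,\mathcal I_\Sigma^T(2T))=0$ for large $T$. So the sections of $\cO_S(2T)$ realize all $T$-jets on $\Sigma$, and for large $T$ these sections are restrictions of forms of degree $2T$.

Curves at infinity and exceptional curves meet $H-E$ positively. So let $F\in\Q[\lambda,u]$ be irreducible, let $h$ be the degree of the curve $F=0$ in our embedding, and let $m_p$ be its multiplicity at $p$. Put $e=\sum_{p\in\Sigma}m_p$. We must show that $e\leq h$. Write $\delta=\deg_uF$ and $M=M(F)$. If $\delta=0$, the curve is a union of vertical lines, each of which has degree $2^t$ and contains at most $n$ points of $\Sigma$. So assume that $\delta\geq1$, and suppose that $e>h$.

On the curve, the function $\lambda$ has degree $\delta$, and the function $u_t$ has degree
$$2^t\deg F_0+\sum_i\deg^+g^t(\alpha_i)\geq2^tM-\delta.$$
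Both degrees are at most $h$, so
\begin{equation}\label{eq:deltaM}
\delta<e\qquad\text{and}\qquad M<2e/2^t.
\end{equation}

Next we bound the singularities. If $\alpha_i$ lies in no disc of level $l$, then $\Gamma(\alpha_i)>2^{-l}$. So at least $\delta-2^lM$ roots lie in the $2^l$ discs of level $l$. By Cauchy--Schwarz, at least $2^{-l}\delta^2-2\delta M-\delta$ ordered pairs of distinct roots share a disc of level $l$. We also have
$$\deg(\alpha_i-\alpha_j)\leq1+\Gamma(\alpha_i)+\Gamma(\alpha_j)-l_{ij},$$
where $l_{ij}$ is the number of levels $1\leq l\leq t$ at which $\alpha_i$ and $\alpha_j$ share a disc. The curves $F=0$ and $\partial F/\partial u=0$ meet with multiplicity at least $m_p(m_p-1)$ at $p$. Therefore
\begin{align*}
\sum_pm_p(m_p-1)&\leq\deg\Res_u(F,\partial F/\partial u)\\
&=(2\delta-1)\deg F_0+\sum_{i\neq j}\deg(\alpha_i-\alpha_j)\\
&\leq2^{-t}\delta^2+(2t+2)\delta M+t\delta.
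\end{align*}
Together with \eqref{eq:deltaM}, this gives
$$\frac{e^2}P\leq\sum_pm_p^2\leq(t+1)e+\frac{(4t+5)e^2}{2^t}.$$
If $C_0\geq2$, the last term is at most $e^2/(2P)$, and so $e\leq4nP$. Using \eqref{eq:deltaM} again,
$$\delta<\frac{2^{n+2}}{C_0n^3}\qquad\text{and}\qquad M<\frac8{C_0n^3}.$$
If $C_0$ is large enough, then $\delta<2^{n-2}$, and Lemma \ref{lem:height} shows that $\alpha_1$ is preperiodic. Let $n'$ be its eventual period. As $e>0$, the curve meets $\Sigma$, so $n\mid n'$. By Bousch's theorem, a point of exact period $n'$ has degree at least $D_{n'}/2\geq2^{n-2}$ over the quadratic extension $\Q(\lambda)$ of $\Q(c)$. Hence $\delta\geq2^{n-2}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $m=0$, and let $t$ be the least integer with $2^t\geq C_0n^4P$. Then $t=\log_2N+O(\log n)$, so we are done if $t>n$. Otherwise, take the $\varphi_i$ from Lemma \ref{lem:jets}. They satisfy $\|\varphi_i\|\leq6^{2T}$, and $T\tau/\kappa\to3$. So the last term of \eqref{eq:master} is at most $6\log_26$, and
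$$n\leq\log_2N+(1-\eta)(n-\log_2N)+O(\log n).$$
Thus $\eta(n-\log_2N)=O(\log n)$, which is the theorem.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:factors} and \ref{cor:count}]
The polynomial $G_2(0,n)$ has degree at most $2^{n-1}$, and each irreducible factor has degree at least $2^n/n^C$. This proves Corollary \ref{cor:factors}. If a center of period $n\geq2$ has degree at most $D$, then $2^n\leq Dn^C$. So $n=O(\log D)$, and then $2^n=O(D(\log D)^C)$. Corollary \ref{cor:count} follows, because there are fewer than $2^n$ centers of period at most $n$.
\end{proof}

\section{Strictly preperiodic case}

In this section $m=2$, so the left side of \eqref{eq:master} is $2n$. We take $t=n$, and choose the $\varphi_i$ so as to control the last term precisely.

\begin{proof}[Proof of Theorem \ref{thm:mis}]
We first replace the powers of $\lambda$ by polynomials of smaller norm. Let $s=\lceil\log_2n\rceil$, and let $Q=a_s(\beta-\beta^2)\in\Z[\beta]$, which has degree $2^s$. At a point of $\Sigma$, write the increment of $a_i(\beta-\beta^2)$ under $\beta\mapsto\beta+X$ as a polynomial in $X/\rho$, and let $e_i$ be the sum of the absolute values of its coefficients. Then $e_0=0$ and $e_{i+1}\leq4e_i+e_i^2+6\rho$. Since $15^s\rho\leq1$, induction gives $e_i\leq15^i\rho\leq1$ for $i\leq s$. So $\|Q\|\leq3$.

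For $j=j_0+2^sj_1$ with $0\leq j_0<2^s$, put $L_j=2^j\beta^{j_0}Q^{j_1}$. This is an element of $\Z[\lambda]$ of degree $j$, and
\begin{equation}\label{eq:Lj}
\log_2\|L_j\|\leq j(1+2/n)+O_n(1).
\end{equation}

Let $\mathcal Y$ be the complex curve $\Phi_n(\beta-\beta^2,u+\beta)=0$. By \eqref{eq:etale}, $\lambda$ and $y$ are local coordinates at each point of $\Sigma$, and $\mathcal Y$ is given there by $y=0$. By Bousch's theorem, $\mathcal Y$ is either irreducible or has two components. In the second case they are exchanged by $(\beta,x)\mapsto(1-\beta,x)$, which preserves $\Sigma$. So a component of degree $D'$ over the $\lambda$-line contains $PD'/D_n$ points of $\Sigma$.

Fix $0\leq b<T$. Let $J_b$ be the space of $(T-b)$-jets at $\Sigma$ of functions on $\mathcal Y$, which has dimension $n_b=P(T-b)$. Let $V_j$ be the span of the $L_iu^k$ with $i<j$ and $k<D_n$. A nonzero element of $V_j$ is nonzero on some component of $\mathcal Y$. It has at most $D'(j+D_n)$ zeros there, because periodic points lie in $\mathbb D$. Hence $V_j\to J_b$ is injective when $j+D_n<n_b/D_n$.

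Since $V_{j+1}=V_j+\lambda V_j$ for $j\geq1$, the images of the $V_j$ increase strictly until they stabilize, and their union is $J_b$. As $\dim V_j=jD_n$, it follows that $V_j\to J_b$ is surjective for some $j\leq n_b/D_n+O_n(1)$. So $J_b$ has a basis of elements $L_ju^k$ whose indices $j$ add up to at most $n_b^2/(2D_n)+O_n(T)$.

Multiply this basis by $y^b$, and let the $\varphi_i$ be the resulting polynomials for all $b<T$. Then $\Delta\neq0$. The exponents of $y$ add up to $\kappa P$, and $\|y\|\leq10$. The indices $j$ add up to at most $\kappa P^2/D_n+O_n(T^2)$. Put $\theta=N/D_n\leq1$, so that $P/D_n=2n\theta$. By \eqref{eq:Lj}, the last term of \eqref{eq:master} is at most $2n\theta+O(1)$. Therefore
\begin{equation}\label{eq:theta}
n(1-2\theta)\leq(1-\eta)(n-\log_2N)+O(\log n).
\end{equation}
Using only $N\geq1$, we get $\theta\geq\eta/4$ for all large $n$. Then $n-\log_2N=O(1)$, and a second use of \eqref{eq:theta} gives $\theta\geq\frac12-O(\log n/n)$. The remaining $n$ are covered by enlarging $C'$.
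\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two}]
For large $n$, each irreducible factor accounts for more than a third of the degree.
\end{proof}

\section{Appendix}

Here we prove Lemma \ref{lem:height}. Over $\F_2[\lambda]$, the map $g$ is additive and gives the action of $\lambda$ on the Carlitz module. Its preperiodic points are the torsion points. Call a polynomial in $\F_2[\lambda][u]$ a \textit{torsion polynomial} if it is monic and all its roots are torsion points. Such a polynomial has measure $0$. We use two known results.

\begin{itemize}
\item[(i)] (Denis \cite{Denis}, Th\'eor\`eme 2, slightly weakened; see also \cite{Dem}.) There is $c_2>0$ such that every non-torsion point which is separable of degree $\delta$ over $\F_2(\lambda)$ has canonical height at least $c_2\delta^{-1}(\log2\delta)^{-3}$.
\item[(ii)] (Carlitz; see \cite{Hayes}.) For nonzero $a\in\F_2[\lambda]$, the monic polynomial $\Psi_a$ whose roots are the torsion points with annihilator $(a)$ is irreducible over $\F_2(\lambda)$.
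\end{itemize}

Let $\cA$ be the ring obtained from $\F_2[\lambda,u]$ by inverting all torsion polynomials. Then
\begin{equation}\label{eq:nonneg}
\int\deg h(\bar z_\omega)\,d\omega\geq0\qquad\text{for all nonzero }h\in\cA.
\end{equation}
In particular, $1/\lambda\notin\cA$. For $h\in\F_2(\lambda,u)$, define
$$\ell(h)=\int\deg^+h(\bar z_\omega)\,d\omega,\qquad(\Tr h)\circ g=h(u)+h(u+\lambda).$$
The function $\ell$ is subadditive, and we have $\ell(h\circ g)=\ell(h)$, $\ell(\Tr h)\leq2\ell(h)$ and $\Tr(h\circ g)=0$.

Every torsion polynomial divides $D\circ g$ for some torsion polynomial $D$. So every $h\in\cA$ can be written as $h'\circ g+u\cdot(h''\circ g)$ with $h',h''\in\cA$, and then $\Tr h=\lambda h''$. Thus $\Tr\cA\subset\lambda\cA$, and an element of $\cA$ with trace zero lies in $\cA\circ g$.

\begin{lemma}\label{lem:const}
If $h\in\cA$ and $\ell(h)<1/3$, then $h\in\F_2$.
\end{lemma}

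\begin{proof}
The set of $\omega$ with $\deg h(\bar z_\omega)\geq1$ has measure at most $\ell(h)$, and $h^2+h$ has twice the degree of $h$ there. Elsewhere $h(\bar z_\omega)\in\F_2[[1/\lambda]]$, so $h^2+h$ has degree at most $-1$. Hence the integral in \eqref{eq:nonneg} for $h^2+h$ is at most $3\ell(h)-1<0$. So $h^2+h=0$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $h_0,\dots,h_I\in\F_2(\lambda,u)$ satisfy $h_i+\Tr h_i\in\cA$, and put $h=\sum_ih_i\circ g^i$. If $\ell(h)<1/18$, then $h\in\F_2$ and all $h_i$ lie in $\cA$.
\end{lemma}

\begin{proof}
Put $\psi=\Tr h=\Tr h_0$. Then $\psi+\Tr\psi=\Tr(h_0+\Tr h_0)$ lies in $\lambda\cA$, and $\ell(\psi+\Tr\psi)\leq6\ell(h)<1/3$. By Lemma \ref{lem:const}, and since $1\notin\lambda\cA$, we get $\Tr\psi=\psi$.

We claim that $\psi=0$. The set $\Pi$ of finite poles of $\psi$, as a function of $u$, satisfies $\Pi\subset g(\Pi)$. So $g$ permutes $\Pi$. Since $g'=\lambda$, a pole of $\psi$ of order $j$ at $v$ gives a pole of $\Tr\psi$ of order $j$ at $g(v)$, with leading coefficient multiplied by $\lambda^j$. Going around a cycle would give that a positive power of $\lambda$ equals $1$. So $\Pi$ is empty, and $\psi$ is a polynomial in $u$. But $\Tr$ lowers the degree of a nonzero polynomial, which proves the claim.

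It follows that $h_0=h_0+\Tr h_0\in\cA$, and that $h_0=h_0'\circ g$ with $h_0'\in\cA$. If $I=0$, Lemma \ref{lem:const} finishes the proof. Otherwise we apply induction on $I$ to $h_0'+h_1,h_2,\dots,h_I$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:height}]
Choose $c_1\leq c_2$ so small that the hypothesis forces $M(F)<1/18$. Scale $F$ to be primitive in $\Z[\lambda,u]$, and let $\bar F$ be its reduction modulo $2$. Since $\deg\bar F(\bar z_\omega)\leq\deg F(z_\omega)$, we have $M(\bar F)\leq M(F)$.

We first show that $\bar F$ is a torsion polynomial. Let $Q$ be an irreducible factor of $\bar F$, so that $M(Q)\leq M(F)<1$. In particular, $Q$ is monic in $u$. If $\partial Q/\partial u=0$, then $\partial Q/\partial\lambda\neq0$, and its value at $\bar z_\omega$ is the derivative of the Laurent series $Q(\bar z_\omega)$. This gives $0\leq M(\partial Q/\partial\lambda)\leq M(Q)-1$, which is impossible. So $Q$ is separable, and its roots are torsion by (i).

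Next we construct a lift of $\bar F$ with preperiodic roots. If $\lambda\nmid a$ and $i\geq1$, then $\Psi_{\lambda^ia}=(\Psi_a\circ g^i)/(\Psi_a\circ g^{i-1})$. So by (ii),
$$\bar F=\prod_{i=0}^I\bar Q_i\circ g^i,$$
where each $\bar Q_i$ is a product of integer powers of polynomials $\Psi_a$ with $\lambda\nmid a$.

Let $\Lambda\subset\cO$ be the $2$-adic completions of the localizations $\Z[\lambda]_{(2)}\subset\Z[\lambda,u]_{(2)}$. If $\lambda\nmid a$, then $\Psi_a$ divides the separable polynomial $g^L(u)-u$ over $\F_2(\lambda)$ for some $L\geq 1$. By Hensel's lemma, it lifts to a monic factor of $g^L(u)-u$ in $\Lambda[u]$. Over the $2$-adic completion of $\Z((1/\lambda))$, which contains $\Lambda$, the roots of this lift are the $z_\omega$ with $\Psi_a(\bar z_\omega)=0$. They are permuted by $g$. Let $Q_i\in\cO^\times$ be the resulting lift of $\bar Q_i$, and put
$$F^*=\prod_iQ_i\circ g^i.$$
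Then $F^*=\prod(u-z_\omega)$, where $\bar z_\omega$ runs over the roots of $\bar F$ with multiplicity. These $z_\omega$ are preperiodic, so it suffices to show that $F$ is a multiple of $F^*$ by a factor independent of $u$.

Let $\cB\subset\cO$ be obtained from $\Z[\lambda,u]$ by inverting all polynomials whose reduction is a torsion polynomial. Then $\cB\cap2^k\cO=2^k\cB$ and $\cB/2\cB=\cA$, and an element of $\cB$ is a unit if its reduction is. The norm defined by
$$(\Nm\phi)\circ g=\phi(u)\,\phi(-\lambda-u)$$
preserves $\cO$ and $\cB$, and $\Nm Q_i=\pm Q_i$.

We prove by induction on $k\geq1$ that there are an odd integer $b$ and elements $Q_i'\in\cB$ such that
$$F=bF^*(1+2^kh)\qquad\text{and}\qquad Q_i'=Q_i(1+2^kh_i)$$
with $h,h_i\in\cO$. This is clear for $k=1$. Assume it for $k$. To pass to $k+1$, it is enough to show that $\bar h\in\F_2$ and that all $\bar h_i$ lie in $\cA$.

Up to sign, the element $\Nm(Q_i')/Q_i'$ of $\cB$ is congruent to $1+2^k(\bar h_i+\Tr\bar h_i)$ modulo $2^{k+1}$. So $\bar h_i+\Tr\bar h_i\in\cA$. Similarly, $F/(b\prod Q_i'\circ g^i)$ lies in $\cB$, so
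$$\bar h=\phi+\sum_i\bar h_i\circ g^i\qquad\text{for some }\phi\in\cA.$$
By \eqref{eq:dist}, $\deg F^*(z_\omega)=\deg\bar F(\bar z_\omega)\leq\deg F(z_\omega)$. Hence the Laurent series $2^{-k}(F(z_\omega)-bF^*(z_\omega))$ has degree at most $\deg F(z_\omega)$. For almost every $\omega$ its reduction is $\bar F(\bar z_\omega)\bar h(\bar z_\omega)$, so
$$\deg^+\bar h(\bar z_\omega)\leq\deg F(z_\omega)-\deg\bar F(\bar z_\omega).$$
Integrating gives $\ell(\bar h)\leq M(F)<1/18$. Now Lemma \ref{lem:descent}, applied to $\phi+\bar h_0,\bar h_1,\dots,\bar h_I$, completes the induction.

Thus $F$ is congruent to an integer multiple of $F^*$ modulo every power of $2$. Since $F^*$ is monic, these integers converge in $\Z_2$, and $F$ is a constant multiple of $F^*$.
\end{proof}

\end{document}
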